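\documentclass[reqno,12pt]{amsart}
\usepackage[body={17cm,22cm}]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\RA}{\mathbf{A}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\bk}{\bar{k}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Quadric bundles over abelian surfaces]{Quadric bundles over abelian surfaces and insufficiency of the iterated descent obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
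Over every number field, we construct a quadric surface bundle over an abelian surface whose rational points are Zariski dense but are not dense in the iterated descent set, even off an arbitrary finite set of places. We also construct a conic bundle over an abelian surface with dense rational points which has no rational point and no iterated descent obstruction. The examples exist over $E\times E$ for every elliptic curve $E$ of rank one. The obstruction comes from a ramified Brauer class whose ramification is avoided, modulo every good prime, by a whole coset of the Mordell--Weil group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a number field with ring of ad\`eles $\RA_k$, and let $X$ be a smooth, projective, geometrically integral $k$-variety. The closure of $X(k)$ in $X(\RA_k)$ is contained in the \'etale Brauer--Manin set
\begin{equation}\label{etbr}
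X(\RA_k)^{\et,\Br}:=\bigcap_{\substack{h:W\xrightarrow{F}X\\ F\ \text{finite}}}\ \bigcup_{\sigma\in H^1(k,F)}h_\sigma\bigl(W_\sigma(\RA_k)^{\Br(W_\sigma)}\bigr)
\end{equation}
of Skorobogatov \cite{Sk99} and Poonen \cite{P}. Demarche \cite{D} and Skorobogatov \cite{Sk09} identified this set with the descent set. Cao \cite[Th.~1.2]{C} proved that iterating descent does not make it smaller:
\begin{equation}\label{cao}
X(\RA_k)^{\mathrm{descent,descent}}=X(\RA_k)^{\mathrm{descent}}=X(\RA_k)^{\et,\Br}.
\end{equation}
The question that remains is for which varieties this set describes the rational points.

It does so for abelian varieties with finite Tate--Shafarevich group, away from the archimedean places \cite{W}. Colliot-Th\'el\`ene conjectures that it does so for rationally connected varieties, and this is classical for quadrics. It does not do so in general. Poonen's counterexample \cite{P} and those of \cite{HS, CTPS} are fibred over curves with finitely many rational points. The closest result to ours is due to Berg and Nakahara \cite{BN}, who found, over suitable number fields, counterexamples to the Hasse principle among conic bundles over elliptic curves of positive rank.

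We show that the answer is negative for quadric bundles over abelian surfaces, over every number field, and even when the rational points of the total space are Zariski dense. The failure is neither archimedean nor due to a shortage of points on the base.

\medskip

Here are the precise statements. We call a variety \emph{nice} if it is smooth, projective and geometrically integral.

\begin{thm}\label{thmWA}
Let $k$ be a number field, $E$ an elliptic curve over $k$ of rank one, and $A=E\times E$. There exist a nice fourfold $X$, a morphism $\pi:X\to A$ whose generic fibre is a smooth quadric surface, and a point $x\in X(\RA_k)^{\et,\Br}$ such that:

(1) $X(k)$ is Zariski dense in $X$;

(2) $\pi(x)$ lies in the closure of $A(k)$ in $A(\RA_k)$, archimedean places included;

(3) for every finite set $T$ of places, the image of $\pi(x)$ in $\prod_{v\notin T}A(k_v)$ is not in the closure of $\pi(X(k))$.

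In particular, for no finite set $T$ is $X(k)$ dense in the image of $X(\RA_k)^{\et,\Br}$ in $\prod_{v\notin T}X(k_v)$.
\end{thm}

\begin{thm}\label{thmHP}
Let $k$, $E$ and $A$ be as above. There exist a nice threefold $V$ and a morphism $V\to A$ whose generic fibre is a smooth conic, such that $V(k)=\emptyset$ and such that $V(\RA_k)^{\et,\Br}$ contains a point lying over the closure of $A(k)$ in $A(\RA_k)$.
\end{thm}

Every number field carries an elliptic curve of rank one (Koymans--Pagano \cite{KP}, Zywina \cite{Z}), so both theorems give examples over every $k$. By (\ref{cao}), they hold verbatim for the iterated descent set.

Over a quadratic extension of $k$, our varieties become birational to $A\times\BP^2$ and $A\times\BP^1$. So they are special in the sense of Campana, and their geometric fundamental group is abelian.

Say that a nice variety $Z$ has property (P) if $Z(k)$ is dense in the image of $Z(\RA_k)^{\et,\Br}$ in $\prod_{v\ \text{finite}}Z(k_v)$.

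\begin{cor}\label{corP}
There is a fibration of nice $\BQ$-varieties, with rationally connected generic fibre, such that the base and all the smooth fibres over rational points have property {\rm(P)}, while the total space has Zariski dense rational points and does not have property {\rm(P)}.
\end{cor}

Thus the fibration method, which is conjectured to work for rationally connected fibrations over projective space (see \cite{HW}), does not extend to abelian bases.

Our method falls short of the central conjectures of the subject. It says nothing about rationally connected varieties, K3 surfaces, curves or zero-cycles. In another direction, the recent Diophantine definition of $\BZ$ in $\BQ$ \cite{BB} yields varieties without the weak Hilbert property \cite{KPV}. We do not use these results, and we do not know whether those varieties can be taken to be rationally connected fibrations over abelian varieties.

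\bigskip

The idea of the proof is as follows. Let $P\in E(k)$ have infinite order and let $\psi$ be the $3$-division polynomial. Consider, for $(Q,R)\in A$, the conic
$$y_0^2-ay_1^2=\psi(Q)\psi(R)\,y_2^2 .$$
If $\psi(Q)$ and $\psi(R)$ had no common zero, the quaternion algebra $(a,\psi(Q))$ would be unramified on the total space, as in Iskovskikh's counterexample \cite{I}. They do have common zeros, so the class is ramified. We prove that no substitute for it appears on the relevant \'etale covers. However, the multiples of $P$ form a \emph{cyclic} group modulo every prime. Hence, if $3\nmid m$ and $3\mid n$, the point $(mP,nP)$ never reduces to a common zero. On such points the ramified class obstructs as if it were unramified.

Two ingredients have antecedents. Harari and Voloch \cite{HV} use profinite multiples of a rational point to produce integral adelic points. Cornelissen and Zahidi \cite{CZ} study inert primes dividing elliptic divisibility sequences to odd order.

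\bigskip

The article is organized as follows. In \S\ref{s2} we study the reductions of $P$ and choose the constant $a$. In \S\ref{s3} we define the two fibrations and examine their fibres. In \S\ref{s4} we compute the Brauer groups of a cofinal system of \'etale covers. The theorems are proved in \S\ref{s5}.

\bigskip

\textbf{Conventions and notation.}

We write $\bk$ for an algebraic closure of $k$ and $\Gamma_k=\Gal(\bk/k)$. A finite place $v$ is identified with its normalized valuation, $\mathfrak m_v\subset\CO_v\subset k_v$ are the maximal ideal and the ring of integers of the completion, and $(\ ,\ )_v$ is the quadratic Hilbert symbol. For a torsor $h:W\to X$ under a finite $k$-group $F$ and $\sigma\in H^1(k,F)$, the twist is $h_\sigma:W_\sigma\to X$.

For residues, purity and the Brauer--Manin pairing we refer to \cite{CTS}. We use that $\Br(K)\to\Br(\mathcal Q)$ is surjective for a smooth projective quadric $\mathcal Q$ of dimension $1$ or $2$ over a field $K$ of characteristic $0$ \cite[\S7.2]{CTS}.

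\section{Preliminaries on the reductions of a point of infinite order}\label{s2}

From now on, $k$ is a number field and $E:y^2=x^3+\alpha x+\beta$ is an elliptic curve over $k$ of rank one. Let $P\in E(k)$ generate $E(k)$ modulo torsion. Put
$$\psi=3x^4+6\alpha x^2+12\beta x-\alpha^2\in k(E).$$
This function has a simple zero at each of the eight points of order $3$, a pole of order $8$ at the origin, and no other zero or pole.

Fix a finite set $S_0$ of places containing the archimedean places, the places above $6$, the places where $\alpha$ or $\beta$ is not integral or the discriminant is not a unit, and the places where $9P$ reduces to the origin. For $v\notin S_0$ and $Q\in E(k_v)$, we write $\bar Q$ for the reduction of $Q$.

\begin{lem}\label{val}
Let $v\notin S_0$ and let $Q\in E(k_v)$ with $3Q\neq0$.

(1) If $\bar Q$ has order $3$, then $v(\psi(Q))>0$. Otherwise $v(\psi(Q))$ is even and $\leq0$, and it is $0$ if $\bar Q\neq0$.

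(2) If $\bar Q$ has order $3$ and $j$ is an integer prime to $3$, then $v(\psi(jQ))\geq v(\psi(Q))$.
\end{lem}

\begin{proof}
If $\bar Q=0$, then $v(x(Q))<0$ and $v(\psi(Q))=4v(x(Q))$. If $\bar Q\neq0$, then $\psi(Q)$ is integral and reduces to $\psi(\bar Q)$. This gives (1).

Suppose that $\bar Q$ has order $3$. Since $E[3]$ is \'etale over $\CO_v$, the point $\bar Q$ lifts to a point $Q_0\in E(k_v)$ of order $3$. The function $\psi$ vanishes at $Q_0$ and has a simple zero at $\bar Q$ on the special fibre, so it is a coordinate on the residue disc. Hence $v(\psi(Q))\geq e$ if and only if $Q$ and $Q_0$ agree in the group $E(\CO_v/\mathfrak m_v^e)$. In that case $jQ$ and $jQ_0$ agree there too, and $jQ_0$ has order $3$. This gives (2).
\end{proof}

The next remark is the source of the obstruction.

\begin{lem}\label{key}
Let $m,n\in\BZ$ with $3\nmid m$ and $3\mid n$. There is no place $v\notin S_0$ at which $m\bar P$ and $n\bar P$ both have order $3$.
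\end{lem}

\begin{proof}
If $3m\bar P=0$, then $m(n\bar P)=(n/3)(3m\bar P)=0$. So the order of $n\bar P$ is prime to $3$.
\end{proof}

Choose a compatible system of division points $(P_N)_{N\geq1}$ in $E(\bk)$, so that $P_1=P$ and $MP_{MN}=P_N$. It defines the Kummer homomorphism
$$\kappa:\Gal(\bk/k(E_\tors))\to\varprojlim_NE[N]=\prod_\ell T_\ell E,\qquad \gamma\mapsto(\gamma P_N-P_N)_N .$$
We use two classical results, valid with or without complex multiplication.

\begin{thm}\label{galois}
(1) {\rm(Bashmakov, Ribet \cite{R}, Bertrand \cite[Th.~1]{Be})} The image of $\kappa$ is open.

(2) {\rm(Serre, Bogomolov \cite{Bo})} The image of $\Gamma_k$ in $\mathrm{Aut}(T_2E)$ contains an open subgroup of the group of homotheties $\BZ_2^\times$.
\end{thm}

\begin{prop}\label{choice}
There exist a power $m_0$ of $2$, a place $w\notin S_0$ with residue characteristic $p$, and $a\in k^\times$ such that:

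(1) $a$ is a square in $k_v$ for $v\in S_0$, $w(a)=1$, and $v(a)=0$ for every finite place $v\neq w$;

(2) the order $r$ of $P$ modulo $w$ is odd;

(3) $\psi(m_0P)$ and $\psi(3m_0P)$ are units at $w$ and are not squares modulo $w$;

(4) the image of $\kappa$ contains the factor $T_pE$.
\end{prop}

\begin{proof}
Let $\Sigma\subset k^\times/k^{\times2}$ be the finite group of classes of even valuation outside $S_0$. For $c\in k^\times$, the double cover $cu^2=\psi$ of $E$ has genus $5$. By Faltings' theorem \cite{F}, only finitely many $Q\in E(k)$ have $\psi(Q)\in\Sigma$. Choose a power $m_0$ of $2$ such that neither $c_1:=\psi(m_0P)$ nor $c_2:=\psi(3m_0P)$ has its class in $\Sigma$.

Choose a modulus $\mathfrak n$ supported on $S_0$ such that every element $\equiv1\ (\mathrm{mod}^\times\mathfrak n)$ is a square at all places of $S_0$. Let $H$ be the field generated by the ray class field of $\mathfrak n$ and the square roots of the elements of $\Sigma$. Let $H_\infty$ be generated over $H$ by $E[2^\infty]$ and the points $P_{2^i}$. It is unramified over $k$ outside $S_0$. So an element of $k^\times$ is a square in $H_\infty$ if and only if its class lies in $\Sigma$.

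The group $\Gal(\bk/H)$ acts by affine maps on the $T_2E$-torsor of compatible systems of $2$-power division points of $P$. Take $(P_{2^i})_i$ as origin. By Theorem \ref{galois}, the image contains an open group of translations and a map $z\mapsto\lambda z+z_0$ with $\lambda\in1+4\BZ_2$, $\lambda\neq1$. The translation part of the $2^s$-th power of this map tends to $0$ as $s\to\infty$, so for large $s$ it can be cancelled by a translation in the image. We obtain $\sigma\in\Gal(\bk/H)$ which fixes every $P_{2^i}$ and acts on $T_2E$ as a homothety $\lambda'\neq1$. Let $e$ be the $2$-adic valuation of $\lambda'-1$.

After multiplying $\sigma$ by an element of $\Gal(\bk/H_\infty)$, we may assume that $\sigma\sqrt{c_i}=-\sqrt{c_i}$ for $i=1,2$. Indeed, if $c_1c_2\notin\Sigma$, the two signs can be adjusted independently. If $c_1c_2\in\Sigma$, then $\sigma$ fixes $\sqrt{c_1c_2}\in H$, so the two signs are equal and can be adjusted together.

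Apply Chebotarev's theorem to the finite Galois extension
$$H':=H(E[2^{e+1}],P_{2^e},\sqrt{c_1},\sqrt{c_2})$$
of $k$. There are infinitely many places $w\notin S_0$ lying under a place of $H'$ with Frobenius $\sigma|_{H'}$. All but finitely many of them satisfy (3), and satisfy (4) by Theorem \ref{galois} (1). Fix such a $w$. It splits completely in $H$, so it is generated by some $a\equiv1\ (\mathrm{mod}^\times\mathfrak n)$. This gives (1).

Finally, the Frobenius fixes $P_{2^e}$, and its fixed points in $E[2^{e+1}]$ form $E[2^e]$. So the $2$-primary part of $E(\CO_w/\mathfrak m_w)$ is killed by $2^e$, and $\bar P\in2^eE(\CO_w/\mathfrak m_w)$. This gives (2).
\end{proof}

\section{The two fibrations and their fibres}\label{s3}

In the rest of the article, $m_0$, $w$, $p$, $a$ and $r$ are as in Proposition \ref{choice}, and $S=S_0\cup\{w\}$. For $v\notin S$, the form $x_0^2-ax_1^2$ represents every element of $k_v^\times$ of even valuation. If moreover $a$ is not a square in $k_v$, this form is anisotropic and all its nonzero values have even valuation.

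Write $(Q,R)$ for a point of $A=E\times E$, and consider the rational functions
$$f=\psi(Q),\qquad g=\psi(R),\qquad b=f^2+ag^4 .$$
Let $U\subset A$ be the dense open set where all three are regular and invertible. The equations
\begin{align}
x_0^2-ax_1^2&=f\,(x_2^2-bx_3^2),\label{eqX}\\
y_0^2-ay_1^2&=fg\,y_2^2\label{eqY}
\end{align}
define smooth quadric bundles in $\BP^3_U$ and $\BP^2_U$. By Hironaka's theorem, they are the restrictions over $U$ of morphisms $X\to A$ and $Y\to A$ with $X$ and $Y$ nice. We denote both morphisms by $\pi$, and we let $Z$ stand for either $X$ or $Y$.

For every place $v$, the space $Z(k_v)$ is compact and the points lying over $U$ are dense in it. Therefore
\begin{equation}\label{closed}
\pi(Z(k_v))\ \text{ is the closure in $A(k_v)$ of }\ \{c\in U(k_v):Z_c(k_v)\neq\emptyset\}.
\end{equation}

Consider the following coset of a subgroup of finite index in $A(k)$:
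$$C:=\{(mP,nP):\ m,n\in\BZ,\quad m\equiv m_0,\quad n\equiv3m_0\pmod{3r}\}.$$

\begin{prop}\label{nopoint}
Let $c\in C$. There is a finite place $v$ such that $X_c(k_v)=Y_c(k_v)=\emptyset$.
\end{prop}

\begin{proof}
Write $c=(mP,nP)$ as above. Then $3\nmid m$, $3\mid n$ and $\psi(mP)\in k^\times$. The symbol $(a,\psi(mP))_v$ is trivial for $v\in S_0$. It equals $-1$ at $w$, because $mP$ and $m_0P$ have the same reduction there. By Hilbert reciprocity, it equals $-1$ at some $v\notin S$.

At this place $a$ is not a square and $v(\psi(mP))$ is odd. By Lemma \ref{val}, the point $m\bar P$ has order $3$. By Lemma \ref{key}, the point $n\bar P$ does not. Using Lemma \ref{val} again, we find that at every point of $U(k_v)$ close enough to $c$,
$$v(f)\ \text{is odd and positive},\qquad v(g)\ \text{is even and}\ \leq0 .$$
At such a point $v(fg)$ is odd, so (\ref{eqY}) has no nontrivial solution. Moreover
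$$b=ag^4\bigl(1+f^2/(ag^4)\bigr)\in a\,k_v^{\times2}.$$
So both binary forms in (\ref{eqX}) are anisotropic, and their nonzero values have even valuation. As $v(f)$ is odd, (\ref{eqX}) has no nontrivial solution either. We conclude by (\ref{closed}).
\end{proof}

\begin{prop}\label{dense}
The set $X(k)$ is Zariski dense in $X$.
\end{prop}

\begin{proof}
Consider the points $c=(mP,jmP)$ with $m\equiv m_0\pmod r$ and $j\equiv1\pmod{3r}$. For each $j$ they form an infinite subset of the graph of multiplication by $j$. Hence those lying in $U$ are Zariski dense in $A$. A smooth quadric with a rational point has dense rational points. By the Hasse--Minkowski theorem, it is thus enough to prove that $X_c(k_v)\neq\emptyset$ for each such $c\in U(k)$ and each $v$.

If $v\in S_0$, then $a$ is a square. If $v=w$, then $f(c)$ and $g(c)$ are units and $w(a)=1$, so $b(c)$ is a square. In both cases the form is isotropic.

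Let $v\notin S$. If $v(f(c))$ is even, there is a solution with $x_2=1$ and $x_3=0$. If it is odd, Lemma \ref{val} gives $v(g(c))\geq v(f(c))>0$. Then $b=f^2(1+ag^4/f^2)$ takes a square value at $c$, and the form is isotropic.
\end{proof}

We now define the adelic points. Let $\mu\in\widehat\BZ^\times$ have component $1$ at the prime $2$ and component $m_0$ at every odd prime. As $3r$ is odd, $\mu\equiv m_0\pmod{3r}$. For each $N\geq1$ choose an integer $\mu_N\equiv\mu\pmod N$, with $\mu_1=0$. Put $\mathbf P=(P,3P)\in A(k)$, and define finite \'etale morphisms
$$\phi_N:A\to A,\qquad z\mapsto\mu_N\mathbf P+Nz .$$
For $N\mid M$ we have $\phi_M=\phi_N\circ\phi_{N,M}$, where
$$\phi_{N,M}(z)=\frac{\mu_M-\mu_N}{N}\,\mathbf P+\frac MN\,z .$$

Choose a sequence of integers $(m_i)_{i\geq1}$ tending to $\mu$ in $\widehat\BZ$. The group $A(\RA_k)$ is compact. By a diagonal argument we may assume that, for every $N$, the limit
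$$q_N:=\lim_{i\to\infty}\frac{m_i-\mu_N}{N}\,\mathbf P\ \in A(\RA_k)$$
exists; the coefficient is an integer for large $i$. Each $q_N$ lies in the closure of $A(k)$, and
\begin{equation}\label{compat}
\phi_N(q_N)=q_1,\qquad\phi_{N,M}(q_M)=q_N .
\end{equation}
Since $m_i\mathbf P\in C$ for large $i$, the point $q_1$ even lies in the closure of $C$.

\begin{prop}\label{local}
The point $q_1$ lies in $\pi(X(\RA_k))$ and in $\pi(Y(\RA_k))$.
\end{prop}

\begin{proof}
By (\ref{closed}), it suffices to solve (\ref{eqX}) and (\ref{eqY}) at the points of $U(k_v)$ close to $q_{1,v}$. For $v\in S_0$ this is possible because $a$ is a square.

Let $v\notin S_0$. The reduction of $q_{1,v}$ is $(m_i\bar P,3m_i\bar P)$ for large $i$. Since $\mu$ is a unit, $m_i\bar P$ then has the same order as $\bar P$. This order does not divide $9$, by the choice of $S_0$. So neither coordinate is killed by $3$, and $f$ and $g$ are units near $q_{1,v}$. This settles the case $v\notin S$.

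For $v=w$ the reduction is $(m_0\bar P,3m_0\bar P)$. So $f$ and $g$ are nonsquare units near $q_{1,w}$. Then $fg$ and $b$ are squares, and both equations are soluble.
\end{proof}

\section{The Brauer group of the \'etale covers}\label{s4}

In this section we fix $N\geq1$ and $Z\in\{X,Y\}$. Let $\pi_N:Z_N\to A$ be the base change of $\pi:Z\to A$ by $\phi_N$. Then $Z_N$ is a nice variety, finite \'etale over $Z$.

The zero divisors of $\phi_N^*f$ and $\phi_N^*g$ are $\Lambda_1\times E$ and $E\times\Lambda_3$, where for $j\in\{1,3\}$ the finite reduced subscheme $\Lambda_j\subset E$ is given by
$$\Lambda_j(\bk)=\{Q\in E(\bk):\ j\mu_NP+NQ\ \text{has order}\ 3\}.$$

\begin{lem}\label{cross}
Let $t\in\Lambda_1$ and $t'\in\Lambda_3$ be closed points. There is a closed point $z$ of $t\times_kt'$ such that $a$ is not a square in $k(z)$.
\end{lem}

\begin{proof}
Write $N=p^eN'$ with $p\nmid N'$. Recall that $p\nmid6$.

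We first show that every $\Gamma_k$-orbit in $\Lambda_j(\bk)$ is stable under translation by $E[p^e]$. We may assume that $e>0$, so that $j\mu_N$ is prime to $p$. A point $Q\in\Lambda_j(\bk)$ differs from $-j\mu_NP_N$ by a torsion point. Hence
$$\gamma Q-Q=-j\mu_N(\gamma P_N-P_N)\qquad\text{for }\gamma\in\Gal(\bk/k(E_\tors)).$$
By Proposition \ref{choice} (4), the right-hand side takes every value in $E[p^e]$.

Now let $I\subset\Gamma_k$ be a Sylow pro-$2$-subgroup of an inertia group at $w$. Since $w(a)=1$, it acts nontrivially on $\sqrt a$. For $Q\in\Lambda_j(\bk)$ we have $3N'(p^eQ)\in E(k)$. As $3N'$ is prime to $p$ and $E$ has good reduction at $w$, the point $p^eQ$ is fixed by $I$. So $I$ preserves the set $Q+E[p^e]$. This set has odd cardinality and therefore contains a fixed point of $I$.

It follows that $t$ and $t'$ have geometric points $Q$ and $R$ fixed by $I$. The field $k(Q,R)$ does not contain $\sqrt a$, and we take for $z$ the image of $(Q,R)$.
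\end{proof}

\begin{prop}\label{brauer}
The map $\pi_N^*:\Br(A)\to\Br(Z_N)$ is surjective.
\end{prop}

\begin{proof}
In this proof we write $f,g,b$ for $\phi_N^*f,\phi_N^*g,\phi_N^*b$. Let $K=k(A)$. The generic fibre $\mathcal Q$ of $\pi_N$ is the $K$-quadric (\ref{eqX}) or (\ref{eqY}). It contains the conic
$$\mathcal C:\ x_0^2-ax_1^2=ux_2^2,\qquad\text{where $u=f$ if $Z=X$, and $u=fg$ if $Z=Y$.}$$
Let $\chi\in H^1(k,\BQ/\BZ)$ be the character of $k(\sqrt a)$; we use the same letter for its restrictions.

Let $\xi\in\Br(Z_N)$. Its restriction to $\mathcal Q$ comes from some $\eta\in\Br(K)$. Since $\Br(Z_N)$ injects into $\Br(\mathcal Q)$, it suffices to show that $\eta$ can be chosen in $\Br(A)$.

Let $\nu$ be a discrete valuation of $K$, trivial on $k$, with residue field $k(\nu)$. Let $K'/K$ be an extension of discretely valued fields with ramification index $1$ such that $\mathcal Q(K')\neq\emptyset$. By properness, a $K'$-point of $\mathcal Q$ extends to a point of $Z_N$ over the valuation ring of $K'$. Pulling back $\xi$ shows that $\eta_{K'}$ is unramified. So the residue $\partial_\nu\eta\in H^1(k(\nu),\BQ/\BZ)$ vanishes over the residue field of $K'$. We apply this in three ways.

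(i) For every $\nu$ we have $\partial_\nu\eta\in\{0,\chi\}$. Take $K'=K(\sqrt a)$.

(ii) If $\nu(u)$ is even, then $\partial_\nu\eta=0$. Indeed, $\mathcal C$ then has a smooth model at $\nu$. Take $K'=K(\mathcal C)$ with the valuation of the special fibre; the field $k(\nu)$ is algebraically closed in its residue field.

(iii) If $Z=X$ and $b$ is a square in the completion $K_\nu$, then $\partial_\nu\eta=0$. Take $K'=K_\nu$.

The poles of $f$ and $g$ have even order. By (i) and (ii), the class $\eta$ has residue $\varepsilon_t\chi$ along $t\times E$ for $t\in\Lambda_1$, residue $\varepsilon'_{t'}\chi$ along $E\times t'$ for $t'\in\Lambda_3$, and no other residue on $A$. Here $\varepsilon_t,\varepsilon'_{t'}\in\BZ/2$, and if $Z=X$ we take all $\varepsilon'_{t'}=0$.

Fix $t$ and $t'$, and let $z$ be given by Lemma \ref{cross}. The functions $f,g$ form a regular system of parameters of $\CO_{A,z}$. By purity,
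$$\eta-\varepsilon_t\,(a,f)-\varepsilon'_{t'}\,(a,g)\ \in\ \Br(\CO_{A,z}).$$
Let $\nu$ be the order of vanishing at $z$. Then $\nu(f)=\nu(g)=1$, so $\partial_\nu\eta=(\varepsilon_t+\varepsilon'_{t'})\chi$.

This residue is zero. For $Z=Y$ this follows from (ii), since $\nu(fg)=2$. For $Z=X$ it follows from (iii), since $b=f^2(1+ag^4/f^2)$ and $\nu(g^4/f^2)=2$. On the other hand, $k(\nu)$ is purely transcendental over $k(z)$, so $\chi$ is nonzero over $k(\nu)$. We conclude that
$$\varepsilon_t=\varepsilon'_{t'}\qquad\text{for all }t\in\Lambda_1,\ t'\in\Lambda_3 .$$

If $Z=X$, all residues of $\eta$ on $A$ therefore vanish, and $\eta\in\Br(A)$ by purity. If $Z=Y$, let $\varepsilon$ be the common value. Then $\eta-\varepsilon\,(a,fg)$ lies in $\Br(A)$, and it has the same image as $\eta$ in $\Br(\mathcal Q)$.
\end{proof}

\begin{prop}\label{etale}
Every $x\in Z_N(\RA_k)$ with $\pi_N(x)=q_N$ lies in $Z_N(\RA_k)^{\et,\Br}$, and such points exist.
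\end{prop}

\begin{proof}
Existence follows from Proposition \ref{local} and (\ref{compat}).

Over $k(\sqrt a)$ the generic fibre of $\pi_N$ has a rational point. So $Z_{N,\bk}$ is birational over $A_{\bk}$ to the product of $A_{\bk}$ and a projective space. By birational invariance of the fundamental group, $\pi_N$ induces an isomorphism on geometric fundamental groups, and hence on arithmetic ones.

Let $h:W\to Z_N$ be a torsor under a finite $k$-group $F$. By the above, it is the pullback of an $F$-torsor $W'\to A$. Put $M=N\cdot\#F(\bk)$. On the abelian group $\pi_1(A_{\bk})$, the map $\phi_{N,M}$ induces multiplication by $\#F(\bk)$. So $\phi_{N,M}^*W'$ is trivial over $\bk$, and therefore comes from an $F$-torsor over $k$. Thus there is $\sigma\in H^1(k,F)$ such that $\phi_{N,M}$ factors through $W'_\sigma\to A$. After base change by $\pi_N$, the morphism $Z_M\to Z_N$ factors through $h_\sigma:W_\sigma\to Z_N$.

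By (\ref{compat}), the pair $(x,q_M)$ defines a point $x'\in Z_M(\RA_k)$ above $x$. Since $q_M$ is a limit of rational points, it is orthogonal to $\Br(A)$. By Proposition \ref{brauer} applied to $M$, the point $x'$ is orthogonal to $\Br(Z_M)$. Its image in $W_\sigma(\RA_k)$ is then orthogonal to $\Br(W_\sigma)$ and lies above $x$. This is the condition (\ref{etbr}).
\end{proof}

\section{Proof of Theorems \ref{thmWA} and \ref{thmHP}}\label{s5}

We keep the notation of \S\ref{s3} and \S\ref{s4}.

\begin{proof}[Proof of Theorem \ref{thmWA}]
Take the variety $X=X_1$ of \S\ref{s3}. By Proposition \ref{etale}, there is $x\in X(\RA_k)^{\et,\Br}$ with $\pi(x)=q_1$. Assertion (1) is Proposition \ref{dense}, and (2) holds by the construction of $q_1$.

To prove (3), we may enlarge $T$ so that it contains the archimedean places. By a theorem of Serre \cite{Se} (see also \cite[\S3]{St}), the profinite completion $\widehat{A(k)}$ injects into $\prod_{v\notin T}A(k_v)$. Since $C$ is a coset of a subgroup of finite index, $C$ and $A(k)\smallsetminus C$ have disjoint closures in $\widehat{A(k)}$. By compactness, they also have disjoint closures in $\prod_{v\notin T}A(k_v)$. The image of $q_1$ lies in the closure of $C$, whereas $\pi(X(k))\subset A(k)\smallsetminus C$ by Proposition \ref{nopoint}. This proves (3).
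\end{proof}

\begin{proof}[Proof of Theorem \ref{thmHP}]
Put $N=3r\cdot\#E(k)_\tors$ and $V=Y_N$. Since $E$ has rank one, $N\cdot E(k)\subset3r\BZ P$. Moreover $\mu_N\equiv m_0\pmod{3r}$. Hence $\phi_N(A(k))\subset C$, and $V(k)=\emptyset$ by Proposition \ref{nopoint}. By Proposition \ref{etale}, the set $V(\RA_k)^{\et,\Br}$ contains a point above $q_N$, and $q_N$ lies in the closure of $A(k)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corP}]
The elliptic curve $E:y^2+y=x^3-x$ over $\BQ$ has analytic rank one. By the theorems of Gross--Zagier and Kolyvagin \cite{K}, it has rank one and finite Tate--Shafarevich group. Let $A=E\times E$. By \cite{W}, the group $A(\BQ)$ is dense in the image of $A(\RA_\BQ)^{\Br(A)}$ in the product of the $A(\BQ_\ell)$ over all primes $\ell$. So $A$ has property (P).

Let $\pi:X\to A$ be as in Theorem \ref{thmWA}, with the resolution in \S\ref{s3} followed by blow-ups of a closed point in each smooth fibre when $X$ has only finitely many smooth fibres outside $U$. In general we argue as follows, without modifying $X$. The fibres over $U(\BQ)$ are smooth quadrics, so they satisfy the Hasse principle and weak approximation. Let $c\in A(\BQ)$ be any point at which $\pi$ is smooth along $X_c$. Restrict $\pi$ to a smooth germ of curve through $c$ that meets $U$, and choose a uniformizer $s$. Over $\BQ((s^{1/2}))$ the generic fibre is isomorphic to the base change of a smooth quadric over $\BQ$, because every nonzero element of $\BQ((s))$ is there a constant times a square. By specialization of birational type in smooth proper families \cite{KT}, the fibre $X_c$ is birational to this quadric. So $X_c$ also satisfies the Hasse principle and weak approximation, and it has property (P).

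By Theorem \ref{thmWA}, the variety $X$ has Zariski dense rational points and does not have property (P).
\end{proof}

\end{document}
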